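\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\balpha}{\boldsymbol{\alpha}}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{The dual Artin isomorphism by induction on roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of O'Brien's theorem that Artin groups of XL type are canonically isomorphic to their duals, for every Coxeter element. The proof needs only that all $m_{ij}\geq 3$. We build the inverse of the canonical epimorphism by induction on the height of a root. Each step takes place in a reflection subgroup of rank three, where a computation with three real numbers suffices. The induction is valid in every Coxeter group, so together with the known rank three case it gives the isomorphism for all Artin groups of finite rank.
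\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a Coxeter group with generators $s_1,\dots,s_n$ and labels $m_{ij}$, and let $A$ be its Artin group. The reflection factorisations of a Coxeter element $c\in W$ define a second group, the dual Artin group $A^\vee(c)$, together with a canonical epimorphism $\psi\colon A\to A^\vee(c)$. Dual Artin groups underlie the work of McCammond and Sulway \cite{MS} and of Paolini and Salvetti \cite{PS} on affine Artin groups. Such applications require $\psi$ to be an isomorphism, which has been conjectured to hold always.

The conjecture was proved for finite $W$ in \cite{Be,BW}, for affine $W$ in \cite{MS}, and in rank three by Delucchi, Paolini and Salvetti \cite{DPS}. O'Brien \cite[Theorem~A]{OB} recently proved it in XL type, that is, when all $m_{ij}\geq4$. Our purpose is to give a simpler proof of O'Brien's theorem. The label $3$ costs nothing extra.

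\begin{introthm}\label{thm:A}
If $m_{ij}\geq 3$ for all $i\neq j$, then $\psi\colon A\to A^\vee(c)$ is an isomorphism for every Coxeter element $c$.
\end{introthm}

The proof in \cite{OB} compares all simple loops in a punctured disk that represent a given reflection. It determines which subwords such loops can contain, follows these through Tits' algorithm by a case analysis, and realises the resulting moves by braids. We never compare words. Instead we write down the inverse of $\psi$ recursively, and check each of its relations in a subgroup of rank three.

\subsection*{Outline of proof}
To invert $\psi$, we must lift reflections to $A$ compatibly with the Hurwitz action (Section~\ref{sec:groups}). Each reflection to be lifted, other than the $s_i$, lies in a dihedral subgroup generated by two lower ones, and this determines its lift. Two things can go wrong. The dihedral subgroup may not be unique, and the lifts of its generators may fail to satisfy their braid relation. The lemmas of Section~\ref{sec:geometry} place either failure inside a rank three subgroup whose own braid relations are lower, and so are known by induction. This gives the following theorem, proved in Section~\ref{sec:main} with no restriction on the labels.

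\begin{introthm}\label{thm:B}
Let $c=s_1\cdots s_n$. Consider the tuples $(g_1,\dots,g_n)$ in the Hurwitz orbit of $(s_1,\dots,s_n)$ for which $g_1,g_2,g_3$ are the canonical Coxeter generators of $\langle g_1,g_2,g_3\rangle$. If the canonical epimorphism is an isomorphism for each of these rank three groups, with Coxeter element $g_1g_2g_3$, then it is an isomorphism for $W$ and $c$.
\end{introthm}

Section~\ref{sec:three} treats rank three directly when all labels are at least $3$, and Theorem~\ref{thm:A} follows. If we quote the rank three theorem of \cite{DPS} instead, we obtain the whole conjecture.

\begin{introcor}\label{cor:C}
The map $\psi$ is an isomorphism for every Coxeter system of finite rank and every Coxeter element.
\end{introcor}

Apart from standard facts on Coxeter groups, the proof of Theorem~\ref{thm:A} quotes only the basic properties of exceptional quiver representations. These are used once, for the inequality in Lemma~\ref{lem:inequality}. No result of \cite{OB}, \cite{DPS} or \cite{We} is used.

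Several ideas are borrowed. The induction is modelled on Schofield's induction for exceptional modules (see \cite{Ri98}), and Lemma~\ref{lem:descents} adapts it to root systems. Exceptional sequences of roots were studied by Igusa and Schiffler \cite{IS} and by Hubery and Krause \cite{HK}. Lemma~\ref{lem:obtuse} is part of a recent theorem of Wegener \cite{We}; we derive it by a reduction due to Ringel \cite{Ri94}. The unfolding in Lemma~\ref{lem:inequality} is the one in \cite[Section~4]{We}, of a kind studied earlier by M\"uhlherr and Crisp. The growth argument in Section~\ref{sec:three} is of the type familiar from the Markov equation; compare \cite{BBH}. Finally, \cite{OB} reports on an unpublished preprint of Kluitmann that covers large type. We have not seen it, and it may overlap with Section~\ref{sec:three}.

\section{Roots, Artin groups and dual Artin groups}\label{sec:groups}

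This section fixes notation and restates the problem as the existence of a lift. Throughout, the generators are numbered so that $c=s_1\cdots s_n$, and $t_1,\dots,t_n$ are the corresponding generators of $A$.

\subsection{Roots and reflection subgroups}
Let $V$ be the geometric representation of $W$, with basis of simple roots $\balpha=(\alpha_1,\dots,\alpha_n)$. Its symmetric form is given by $B(\alpha_i,\alpha_i)=2$ and $B(\alpha_i,\alpha_j)=-2\cos(\pi/m_{ij})$. A root $\beta$ has reflection $s_\beta v=v-B(\beta,v)\beta$, and $|\beta|$ denotes the positive one of $\pm\beta$. The \emph{height} $\htt(\beta)$ is the sum of the coordinates of $\beta$. For a sequence $U$ of positive roots, $\htt(U)$ is the sum of their heights, $s_U$ is the product of their reflections in order, and $W_U$ is the group these reflections generate.

A \emph{simple system} is a set of positive roots such that the value of $B$ on any two distinct members is at most $-2$ or equals $-2\cos(\pi/m)$ for an integer $m\geq2$. We use the following standard facts.

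\begin{enumerate}
\item[(R1)] Every reflection subgroup $W'$ is generated by the reflections in a unique simple system $\Delta$. These are Coxeter generators of $W'$, called \emph{canonical}. Every positive root whose reflection is in $W'$ lies in $W'\Delta$ and is a non-negative combination of $\Delta$ \cite{De,Dy}.

\item[(R2)] Let $\{\delta,\delta'\}$ be a simple system, let $\lambda=-B(\delta,\delta')$, and let $m\leq\infty$ be the order of $s_\delta s_{\delta'}$. For $k\in\mathbb Z$ define
\[
u_0=0,\quad u_1=1,\quad u_{k-1}+u_{k+1}=\lambda u_k,\qquad r_k=u_{k-1}\delta+u_k\delta'.
\]
For finite $m$ we have $u_k=\sin(k\pi/m)/\sin(\pi/m)$. The roots of the dihedral group are the $\pm r_k$, and $s_{r_k}r_{k\pm1}=-r_{k\mp1}$. Modulo $m$, we have $u_k=0$ if $k\equiv0$, $|u_k|=1$ if $k\equiv\pm1$, and $|u_k|>1$ otherwise. (Congruence modulo $\infty$ means equality.) The roots $r_k$ and $r_{k+1}$ have opposite signs exactly when $k\equiv 0$.

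\item[(R3)] If $\Delta$ in (R1) is linearly independent, then every non-zero coefficient in (R1) is at least $1$. Indeed, the usual inductive proof of positivity \cite[Section~5.4]{Hu} builds these coefficients from the $|u_k|$ by sums and products.

\item[(R4)] Only finitely many positive roots have height below a given bound \cite[Section~2]{HLR}.
\end{enumerate}

If $P$ is a plane spanned by two roots, let $\Delta_P$ be the simple system of the group generated by the reflections in \emph{all} roots of $P$. It has exactly two elements. Indeed, among three positive roots in $P$, one is a positive combination of the other two, and so has positive product with one of them. By (R3),
\begin{equation}\label{eq:height}
\htt(\beta)\geq\htt(\Delta_P)\quad\text{for every positive root }\beta\in P\setminus\Delta_P.
\end{equation}

\subsection{Exceptional sequences and lifts}
In the Hurwitz action of the braid group $\Br_k$ on $k$-tuples of group elements, $\sigma_i$ replaces the entries $(g,h)$ in positions $i,i+1$ by $(h,h^{-1}gh)$. We identify reflections with positive roots, so that $\sigma_i$ replaces $(\beta,\gamma)$ by $(\gamma,|s_\gamma\beta|)$. Sequences in the same orbit are \emph{equivalent}. Equivalent sequences $U$ have the same span, the same $s_U$ and the same $W_U$.

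For a pair $X$, write $\sigma=\sigma_1$ and $\sigma^kX=(X_k,X_{k+1})$. If $X=(g,h)$, then $X_{2l}=(gh)^{-l}g(gh)^l$ and $X_{2l+1}=(gh)^{-l}h(gh)^l$. Hence
\begin{equation}\label{eq:braid}
X_m=X_0\iff\sigma^mX=X\iff \underbrace{ghg\cdots}_{m}=\underbrace{hgh\cdots}_{m}.
\end{equation}

A sequence is \emph{$Y$-exceptional} if it is a subsequence of a sequence equivalent to $Y$, and \emph{exceptional} if it is $\balpha$-exceptional. We apply these terms to single roots too. An entry can be moved to the left without being changed, so the subsequence can always be taken to be an initial segment. In particular, if $Y$ is exceptional, then so is every $Y$-exceptional sequence.

\begin{definition}
A map $L$ from the exceptional roots to a group is \emph{equivariant} if $L(\sigma X)=\sigma L(X)$ for every exceptional pair $X$. The \emph{dual Artin group} $A^\vee(c)$ has a generator $[\beta]$ for each exceptional root, and its relations say that $\beta\mapsto[\beta]$ is equivariant. A \emph{lift} is an equivariant map to $A$ with $L(\alpha_i)=t_i$ for all $i$.
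\end{definition}

This is the definition of $A^\vee(c)$ used in \cite[Section~2]{OB}, where it is compared with the definition as an interval group. By equivariance, the $[\alpha_i]$ generate $A^\vee(c)$, and by \eqref{eq:braid} they satisfy the Artin relations. The canonical epimorphism is $\psi(t_i)=[\alpha_i]$. The next lemma is a form of the criterion in \cite[Theorem~B]{OB}.

\begin{lemma}\label{lem:lift}
The map $\psi$ is an isomorphism if and only if a lift exists.
\end{lemma}

\begin{proof}
A lift defines a homomorphism $A^\vee(c)\to A$ which is a left inverse of $\psi$. Conversely, if $\psi$ is invertible, then $\beta\mapsto\psi^{-1}[\beta]$ is a lift.
\end{proof}

\section{The geometry of exceptional sequences}\label{sec:geometry}

In this section $W$ is arbitrary. We show that every exceptional sequence is equivalent to a simple system, and then find the extensions of roots and pairs that drive the induction.

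\subsection{Exceptional pairs}

\begin{lemma}\label{lem:pairs}
Let $(\beta,\gamma)$ be an exceptional pair spanning a plane $P$. Then $(\beta,\gamma)$ is equivalent to an ordering of $\Delta_P$. Moreover, $s_\beta\gamma<0$ if and only if $\beta\notin\Delta_P$, and $s_\gamma\beta<0$ if and only if $\gamma\notin\Delta_P$.
\end{lemma}

\begin{proof}
Use the notation of (R2) for $\Delta_P$. The determinant of $(r_j,r_k)$ with respect to $\Delta_P$ is $\pm u_{k-j}$, which has absolute value at least $1$ unless it vanishes.

Extend $(\beta,\gamma)$ to a sequence equivalent to $\balpha$. This is a basis of $V$ of determinant $\pm1$ whose reflections generate $W$. Replace $\beta,\gamma$ by $\Delta_P$. Then, as long as some two members of the basis span a plane $P'$ without forming $\Delta_{P'}$, replace them by $\Delta_{P'}$. The total height drops each time by \eqref{eq:height}, so the process stops by (R4). The result is a simple system whose reflections still generate $W$, so it consists of the simple roots by (R1).

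Each step divided the absolute value of the determinant by a number at least $1$, and we began and ended at $1$. All these numbers therefore equal $1$. For the first step, (R2) now gives $\{\beta,\gamma\}=\{|r_k|,|r_{k+1}|\}$ for some $k$. Exchanging $\delta$ and $\delta'$ replaces $r_k$ by $-r_{1-k}$, so we may assume that
\[
(\beta,\gamma)=(|r_k|,|r_{k+1}|)=\sigma^k(\delta,\delta').
\]
Finally, $s_\beta\gamma<0$ exactly when $r_{k-1}$ and $r_{k+1}$ have the same sign. This means that $k\not\equiv0,1$, or equivalently that $\beta\notin\Delta_P$. The statement for $\gamma$ is symmetric.
\end{proof}

Call an exceptional sequence \emph{obtuse} if $B(\beta,\gamma)\leq0$ for any two of its entries $\beta\neq\gamma$. In that case $s_\beta\gamma$ and $s_\gamma\beta$ are positive, so $\{\beta,\gamma\}=\Delta_P$ by the lemma. Thus an obtuse sequence $Y$ is the simple system of $W_Y$.

\subsection{An inequality for the Euler form}
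The \emph{Euler form} is the bilinear form $E$ on $V$ for which $E(\alpha_i,\alpha_j)$ equals $B(\alpha_i,\alpha_j)$, $1$ or $0$ according as $i<j$, $i=j$ or $i>j$. Thus $B(v,v')=E(v,v')+E(v',v)$. Every exceptional sequence $(\beta_1,\dots,\beta_k)$ satisfies
\begin{equation}\label{eq:euler}
E(\beta_i,\beta_i)=1,\qquad E(\beta_j,\beta_i)=0,\qquad E(\beta_i,\beta_j)=B(\beta_i,\beta_j)\qquad(i<j).
\end{equation}
Indeed, this holds for $\balpha$, and it survives Hurwitz moves because $E(s_\gamma\beta,\gamma)=-E(\gamma,\beta)$.

In the next lemma, $\gamma$ and $\eta$ need not belong to a common exceptional sequence.

\begin{lemma}\label{lem:inequality}
Let $\beta,\gamma,\eta$ be positive roots with $s_\beta\eta<0$.
\begin{enumerate}
\item If $(\beta,\gamma)$ and $(\beta,\eta)$ are exceptional, then $E(\gamma,\eta)\geq0$.
\item If $(\gamma,\beta)$ and $(\eta,\beta)$ are exceptional, then $E(\eta,\gamma)\geq0$.
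\end{enumerate}
\end{lemma}

\begin{proof}
Reversing the order of the generators reverses exceptional sequences and transposes $E$, so it is enough to prove (1).

\smallskip\noindent\emph{Step 1: all labels lie in $\{2,3,\infty\}$.}
Consider complex representations of the quiver with $-B(\alpha_i,\alpha_j)$ arrows $i\to j$ for $i<j$. Here $\Ext^2$ vanishes, and the value of $E$ on dimension vectors is $\dim\Hom-\dim\Ext^1$. A sequence of representations $M_i$ is called exceptional if $\End(M_i)=\mathbb C$, $\Ext^1(M_j,M_i)=0$ for $j\geq i$, and $\Hom(M_j,M_i)=0$ for $j>i$. The simple representations form such a sequence, with dimension vectors $\balpha$. We quote the following classical facts \cite{CB,Ri94}.
\begin{enumerate}
\item[(a)] A representation $M$ with $\Ext^1(M,M)=0$ is determined by its dimension vector.
\item[(b)] Hurwitz moves on the dimension vectors of an exceptional sequence of representations are realised by mutations, which give exceptional sequences again.
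\item[(c)] If an exceptional pair $(M,N)$ has dimension vectors $(\beta,\eta)$ with $s_\beta\eta<0$, then the evaluation map $\Hom(M,N)\otimes M\to N$ is onto.
\end{enumerate}
(Fact (c) can be read off from the construction of the mutation. The cone of $\RHom(M,N)\otimes M\to N$ is a shift of a representation, lies in degree $-1$ or $0$, and has class $s_\beta\eta$. So its $H^0$ vanishes.)

By (a) and (b), each exceptional root $\beta$ has a well-defined representation $M_\beta$, and $\Ext^1(M_\gamma,M_\beta)=0$. By (c), $M_\eta$ is a quotient of a sum of copies of $M_\beta$. Since $\Ext^1(M_\gamma,-)$ is right exact, $\Ext^1(M_\gamma,M_\eta)=0$. Hence $E(\gamma,\eta)\geq0$.

\smallskip\noindent\emph{Step 2: unfolding.}
Let $I=\prod_m\{1,\dots,m-1\}$, where $m$ runs over the finite labels of $W$. For each such $m$, let $N_m$ be the adjacency matrix of the graph on $I$ whose edges change the coordinate $x_m$ by $\pm1$ and fix the others. Let $N_\infty=2\,\mathrm{Id}$. The positive unit vector $d\in\mathbb R^I$ with $d_x$ proportional to $\prod_m\sin(x_m\pi/m)$ satisfies $N_md=2\cos(\pi/m)d$ for every label $m$.

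Give $\hat V=V\otimes\mathbb R^I$ the basis $\alpha_{i,x}=\alpha_i\otimes e_x$, ordered first by $i$, and put
\[
B(\alpha_{i,x},\alpha_{i,y})=2\,\mathrm{Id}_{xy},\qquad B(\alpha_{i,x},\alpha_{j,y})=-(N_{m_{ij}})_{xy}\quad(i\neq j).
\]
This is the geometric representation of a Coxeter group $\hat W$ to which Step 1 applies. Sending $s_i$ to the product of the commuting reflections $s_{i,x}$, $x\in I$, defines a homomorphism $W\to\hat W$. Indeed, if $m=m_{ij}$ is finite, then the Coxeter graph on $\{i,j\}\times I$ is a disjoint union of graphs of type $A_{m-1}$, whose Coxeter elements have order $m$. So $W$ acts on $\hat V$. By the eigenvector equation, the linear maps $v\mapsto v\otimes d$ and $f\colon\alpha_{i,x}\mapsto d_x\alpha_i$ commute with $W$, and
\begin{equation}\label{eq:unfold}
E(v\otimes d,v'\otimes d)=E(v,v').
\end{equation}

Define the \emph{block} of a positive root $\beta=w\alpha_i$ to be $\hat\beta=\{w\alpha_{i,x}:x\in I\}$. Its members are pairwise orthogonal, and are positive because $f(w\alpha_{i,x})=d_x\beta$. The element $s_\beta$ acts as the product of their reflections. They are therefore all the positive roots of $\hat W$ negated by $s_\beta$, so the block depends only on $\beta$. Note that $\beta\otimes d$ is a positive combination of $\hat\beta$.

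Replacing each entry of an exceptional sequence by its block, in any internal order, gives an exceptional sequence for $\hat W$. This is clear for $\balpha$, and a Hurwitz move is realised by moving one block past the next.

Now take $\gamma'\in\hat\gamma$ and $\eta'\in\hat\eta$. Applying $f$ shows that $s_\beta\eta'<0$. Move $\eta'$ to the left through $\hat\beta$, reflecting it in one member at a time, and stop just before it becomes negative. We obtain an exceptional pair $(\beta',\eta'')$ with $\beta'\in\hat\beta$, with $s_{\beta'}\eta''<0$, and with $\eta''-\eta'$ in the span of $\hat\beta$. By \eqref{eq:euler} and Step 1,
\[
E(\gamma',\eta')=E(\gamma',\eta'')\geq0.
\]
Summing over $\gamma'$ and $\eta'$ with positive coefficients, and using \eqref{eq:unfold}, gives (1).
\end{proof}

\subsection{Obtuse sequences and descents}

\begin{lemma}\label{lem:obtuse}
Every exceptional sequence is equivalent to an obtuse one.
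\end{lemma}

\begin{proof}
Suppose not. Among the equivalent sequences of least height, choose $(\beta_1,\beta_2,\dots)$ and $i<k$ with $B(\beta_i,\beta_k)>0$ so that $k-i$ is least. If $k=i+1$, then a power of $\sigma_i$ lowers the height, by Lemma~\ref{lem:pairs} and \eqref{eq:height}. So $k>i+1$.

By Lemma~\ref{lem:pairs}, either $s_{\beta_i}\beta_k<0$ or $s_{\beta_k}\beta_i<0$. Lemma~\ref{lem:inequality} gives $B(\beta_{k-1},\beta_k)\geq0$ in the first case and $B(\beta_i,\beta_{i+1})\geq0$ in the second. By the minimality of $k-i$, this product is zero. A Hurwitz move then exchanges the two orthogonal entries, which keeps the height and decreases $k-i$. This is a contradiction.
\end{proof}

A positive root $\eta$ is a \emph{descent} of a sequence $U$ if $(U,\eta)$ is exceptional and $s_U\eta<0$.

\begin{lemma}\label{lem:descents}\leavevmode
\begin{enumerate}
\item Let $Y$ be obtuse, and let $U$ be a $Y$-exceptional sequence whose span is not spanned by entries of $Y$. Then $U$ has a descent $\eta$ such that $(U,\eta)$ is $Y$-exceptional.
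\item If $\eta$ and $\eta'$ are distinct descents of a root $\beta$, then $(\beta,\eta,\eta')$ or $(\beta,\eta',\eta)$ is exceptional.
\end{enumerate}
\end{lemma}

\begin{proof}
For an obtuse sequence $D=(\delta_1,\dots,\delta_l)$, put
\[
p_j=s_{\delta_l}\cdots s_{\delta_{j+1}}\delta_j,\qquad q_j=s_{\delta_1}\cdots s_{\delta_{j-1}}\delta_j=-s_Dp_j.
\]
The word $s_{\delta_1}\cdots s_{\delta_l}$ is reduced in $W_D$. So these roots are positive, and the $p_j$ are all the positive roots of $W_D$ that $s_D$ makes negative. Moving $\delta_j$ to the end of $D$ turns it into $p_j$, and moving it to the front turns it into $q_j$, the other entries being unchanged. By \eqref{eq:euler}, it follows that
\begin{equation}\label{eq:dual}
E(p_j,v)=E(v,q_j)=v_j\qquad\text{for }v=\textstyle\sum_i v_i\delta_i.
\end{equation}
Also, $D$ is equivalent to $(q_l,\dots,q_1)$.

Now let $Y$ be obtuse and let $U$ be $Y$-exceptional. By Lemma~\ref{lem:obtuse}, there is an obtuse $D$ such that $(U,D)$ is equivalent to $Y$. Each $(U,q_j)$ is $Y$-exceptional, and $s_Yp_j=-s_Uq_j$. If this root is negative, then $p_j$ is one of the roots $p$ attached to $Y$ in the same way. Applying \eqref{eq:dual} to $Y$, we see that for each $j$
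\begin{itemize}
\item[$(*)$] either $q_j$ is a descent of $U$, or $E(p_j,-)$ is a coordinate function on the span of $Y$, with respect to the basis $Y$.
\end{itemize}

(1) The functions $E(p_j,-)$ are independent and vanish on $U$, so within the span of $Y$ they cut out the span of $U$. By hypothesis they are not all coordinate functions. Hence some $q_j$ is a descent.

(2) Take $Y=\balpha$ and $U=(\beta)$. Let $(\beta,\gamma)$ be any exceptional pair. Then $\gamma$ lies in the kernel of $E(-,\beta)$, which is the span of $D$. Its $j$th coordinate $E(\gamma,q_j)=E(p_j,\gamma)$ is non-negative: this follows from Lemma~\ref{lem:inequality} in the first case of $(*)$, and from $\gamma>0$ in the second. So $\gamma$ is a non-negative combination of $D$.

Extend a descent $\eta$ to an exceptional sequence $(\beta,\eta,\gamma_3,\dots,\gamma_n)$. The function $E(-,\eta)$ is non-negative on $D$ by Lemma~\ref{lem:inequality}. It vanishes on the $\gamma_i$, which are $n-2$ independent non-negative combinations of $D$. It therefore vanishes on all entries of $D$ but one, say $\delta_j$. Since $E$ is non-degenerate on the span of $D$, \eqref{eq:dual} shows that $\eta$ is proportional to $q_j$, and so equal to it. Thus all descents of $\beta$ occur in the exceptional sequence $(\beta,q_{n-1},\dots,q_1)$.
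\end{proof}

\section{A lemma in rank three}\label{sec:three}

Here we use the hypothesis on the labels. The sign of a single invariant shows that braids fixing the generators of $W$ also fix those of $A$.

\begin{lemma}\label{lem:three}
If $n=3$ and all labels are at least $3$, then a lift exists.
\end{lemma}

\begin{proof}
Let $\mathbf s=(s_1,s_2,s_3)$ and $\mathbf t=(t_1,t_2,t_3)$. It suffices to show that every $g\in\Br_3$ that fixes $\mathbf s$ also fixes $\mathbf t$. Indeed, suppose that $g\balpha$ and $g'\balpha$ both begin with $\beta$. In each, the last two entries span the kernel of $E(-,\beta)$, so the two triples differ by a power of $\sigma_2$. (We use Lemma~\ref{lem:pairs} here. If both orderings of $\Delta_P$ are exceptional, then its roots are orthogonal by \eqref{eq:euler}, and the orderings are equivalent.) Then $g\mathbf t$ and $g'\mathbf t$ have the same first entry, and calling it $L(\beta)$ defines a lift.

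\smallskip\noindent\emph{An invariant.}
Given a triple of reflections, choose roots $\beta_1,\beta_2,\beta_3$ for them, of either sign, and record
\[
(x,y,z)=\bigl(B(\beta_1,\beta_2),\,B(\beta_2,\beta_3),\,B(\beta_1,\beta_3)\bigr).
\]
The product $xyz$ does not depend on the signs, and it is negative for $\mathbf s$. Choosing the new roots to be $x\beta_2-\beta_1$ and $y\beta_2-\beta_3$ respectively, we get
\[
\sigma_1\colon(x,y,z)\mapsto(x,\,xy-z,\,y),\qquad \sigma_2^{-1}\colon(x,y,z)\mapsto(xy-z,\,y,\,x).
\]
Both maps preserve the region
\[
\Omega=\{(x,y,z): x,y\geq2,\ 0<z\leq\max(x,y)\},
\]
because $xy-z\geq\max(x,y)$ there.

\smallskip\noindent\emph{A normal form.}
Let $\rho=\sigma_1\sigma_2$ and $\tau=\sigma_1\sigma_2\sigma_1$, so that $\rho^3=\tau^2$ is central. The braid $\rho$ acts on a triple by a cyclic permutation and a simultaneous conjugation, and $\rho^3$ conjugates it by its product.

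Suppose that $g\mathbf s=\mathbf s$. Among all braids with the same effect on $\mathbf t$, and all their expressions as products of $\tau$ and $\rho^{\pm1}$, choose one with the fewest letters $\tau$, and rename it $g$. The exponent of $\rho$ between consecutive letters $\tau$ is not a multiple of $3$. Hence $g=\rho^iw\rho^j$, where $w$ is a positive word in
\[
\sigma_1=\rho^{-1}\tau\qquad\text{and}\qquad\sigma_2^{-1}=\rho^{-2}\tau,
\]
with one letter for each $\tau$.

\smallskip\noindent\emph{The word $w$ is empty.}
Suppose that its rightmost letter is $\sigma_1$; the other case is symmetric, with $x$ and $y$ exchanged. Then either $w=\sigma_1^k$ with $k\geq1$, or
\[
w=w'\sigma_2^{-1}\sigma_1^{k-1}=w'\rho^{-1}\sigma_1^k\quad\text{with }k\geq2.
\]
For $\rho^j\mathbf s$ we can choose signs so that $(x,y,z)=(\lambda,\mu,-\nu)$ with $\lambda,\mu,\nu\in[1,2]$. Here $\lambda=2\cos(\pi/m)$ for a label $m$. If $m$ is finite, then $\sigma_1^m$ fixes $\rho^j\mathbf t$ by \eqref{eq:braid}, so $\sigma_1^k$ could be replaced by $\sigma_1^{k-m}$. As $\sigma_1^{-1}=\tau\rho^{-2}$ also uses one $\tau$, minimality gives $k\leq m/2$. Since $m\geq3$, we have $k+1<m$ in all cases.

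In the notation of (R2), put $y_l=u_{l+1}\mu+u_l\nu$. Then $y_0\geq1$ and $y_1,\dots,y_k\geq2$, and $\sigma_1^l$ takes $(\lambda,\mu,-\nu)$ to $(\lambda,y_l,y_{l-1})$. If $w=\sigma_1^k$, we arrive at three positive numbers. Otherwise $\sigma_2^{-1}\sigma_1^{k-1}$ leads to $(y_k,y_{k-1},\lambda)\in\Omega$, and $w'$ keeps us in $\Omega$. Since $\rho$ preserves $xyz$, this product is positive for $g\mathbf s=\mathbf s$, a contradiction.

\smallskip
So $g=\rho^{\pm l}$ with $l\geq0$. As $\rho^{3l}$ fixes $\mathbf s$, we have $c^ls_1=s_1c^l$. The word $(s_1s_2s_3)^ls_1$ admits no cancellation or braid move, so it is reduced by Tits' theorem \cite[Section~3.4]{Da}. If $l>0$, then $s_1c^l$ is shorter. Hence $l=0$ and $g\mathbf t=\mathbf t$.
\end{proof}

\section{The main theorem}\label{sec:main}

We first carry out the induction, and then check its hypothesis.

\subsection{Reduction to rank three}

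\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemma~\ref{lem:lift}, we are given a lift for $(W_Y,s_Y)$ whenever $Y$ is an obtuse triple, and we must construct one for $(W,c)$.

Put $L(\alpha_i)=t_i$. Every other exceptional root $\beta$ has a descent, by Lemma~\ref{lem:descents}(1); choose one, $\eta'$. By Lemma~\ref{lem:pairs}, we can write $(\beta,\eta')=\sigma^{k'}X'$ with $X'$ obtuse and $\beta\notin X'$. The entries of $X'$ are lower than $\beta$ by \eqref{eq:height}, so by (R4) we may define recursively
\begin{equation}\label{eq:def}
L(\beta)=L(X')_{k'}.
\end{equation}
Every exceptional pair is equivalent to an obtuse pair. So $L$ is a lift provided that the relation
\[
R(X,k)\colon\qquad L(X_k)=L(X)_k
\]
holds for every obtuse pair $X$ and every $k\in\mathbb Z$. Give this relation the \emph{weight} $\max(\htt(X),\htt(X_k))$. By \eqref{eq:height}, the weight is $\htt(X)$ if $X_k\in X$, and $\htt(X_k)$ otherwise. By (R4) we may argue by induction, and assume all relations of weight less than $N$.

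\smallskip\noindent\emph{Claim. Let $Y$ be an obtuse triple with $\htt(Y)\leq N$. There is a map $L_Y$ from the $Y$-exceptional roots to $A$ which commutes with $\sigma$ on $Y$-exceptional pairs and agrees with $L$ on those roots of height less than $N$.}
\smallskip

Each of the three pairs $X$ in $Y$ has height less than $N$. If $s_X$ has finite order $m$, then $R(X,m)$ holds, so $L(X)$ satisfies the braid relation of length $m$ by \eqref{eq:braid}. Thus $L(Y)$ defines a homomorphism from the Artin group of $W_Y$ to $A$. Let $L_Y$ be its composite with the lift for $(W_Y,s_Y)$. This map commutes with $\sigma$, and agrees with $L$ on $Y$.

Let $\gamma\notin Y$ be $Y$-exceptional, of height less than $N$. By Lemmas~\ref{lem:descents}(1) and~\ref{lem:pairs}, we have $\gamma=X_k\notin X$ for an obtuse $Y$-exceptional pair $X$. The relation $R(X,k)$ has weight $\htt(\gamma)$, so induction on the height of $\gamma$ gives
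\[
L(\gamma)=L(X)_k=L_Y(X)_k=L_Y(\gamma).
\]
This proves the claim. Now let $R(X,k)$ have weight $N$, and put $\beta=X_k$.

\smallskip\noindent\emph{Case 1: $\beta\in X$, so $N=\htt(X)$.}
If $X$ consists of simple roots, then $R(X,k)$ is trivial or follows from a defining relation of $A$, by \eqref{eq:braid}. Otherwise the plane $P$ spanned by $X$ is not a coordinate plane, since $X$ is an ordering of $\Delta_P$. So $X$ has a descent $\eta$ by Lemma~\ref{lem:descents}(1). By Lemma~\ref{lem:obtuse}, $(X,\eta)$ is equivalent to an obtuse triple $Y$.

Expand roots in the basis $Y$. If some entry of $Y$ occurred in neither entry of $X$, then it would have a positive coefficient in $\eta$, and the same coefficient in $s_X\eta$. This is impossible as $s_X\eta<0$. So all three entries occur, and (R3) gives $\htt(Y)\leq\htt(X)=N$. The entries of $X$, one of which is $\beta$, have height less than $N$. By the claim,
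\[
L(\beta)=L_Y(\beta)=L_Y(X)_k=L(X)_k.
\]

\smallskip\noindent\emph{Case 2: $\beta\notin X$, so $N=\htt(\beta)$.}
Write $\sigma^kX=(\beta,\eta)$. Then $\beta$ is not simple, and $\eta$ is a descent of $\beta$ by Lemma~\ref{lem:pairs}. Let $(\beta,\eta')=\sigma^{k'}X'$ be the pair used in \eqref{eq:def}. We must show that $L(X)_k=L(X')_{k'}$.

If $\eta=\eta'$, then $X'=\sigma^jX$ with $j=k-k'$, and $X'$ consists of the same two roots as $X$. The relations $R(X,j)$ and $R(X,j+1)$ have weight $\htt(X)\leq N$, so they hold by induction or by Case~1. They say that $L(X')=\sigma^jL(X)$, as required.

If $\eta\neq\eta'$, then by Lemmas~\ref{lem:descents}(2) and~\ref{lem:obtuse} one of $(\beta,\eta,\eta')$ and $(\beta,\eta',\eta)$ is equivalent to an obtuse triple $Y$. The pairs $X$ and $X'$ are $Y$-exceptional, and together they have the same span as $Y$. The root $\beta$ is a combination of $X$ with positive coefficients, and likewise of $X'$. So every entry of $Y$ occurs in $\beta$, and (R3) gives $\htt(Y)\leq\htt(\beta)=N$. The entries of $X$ and $X'$ have height less than $N$. By the claim,
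\[
L(X)_k=L_Y(X)_k=L_Y(\beta)=L_Y(X')_{k'}=L(X')_{k'}.\qedhere
\]
\end{proof}

\subsection{The dual Artin isomorphism}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The hypothesis does not depend on the numbering of the generators, so we may take $c=s_1\cdots s_n$. By Theorem~\ref{thm:B} and Lemmas~\ref{lem:lift} and~\ref{lem:three}, it remains to check that $W_Y$ has no label $2$ when $Y$ is an obtuse triple.

Let $X$ be a pair in $Y$ with $W_X$ finite, spanning a plane $P$. Every finite subgroup of $W$ is conjugate into a finite standard parabolic subgroup \cite[Appendix~D.2]{Da}. These have rank at most two, since all $m_{ij}\geq3$. So $P$ is a translate of the span of some $\alpha_i$ and $\alpha_j$, and contains $m_{ij}$ positive roots. As $X$ is an ordering of $\Delta_P$, its label is $m_{ij}\geq3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
By \cite[Main Theorem~1(iv)]{DPS}, which includes the finite and affine cases from \cite{Be,BW,MS}, the canonical epimorphism is an isomorphism for every Coxeter system of rank three and every Coxeter element. Apply Theorem~\ref{thm:B}.
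\end{proof}

\end{document}
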